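\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{Main}{Theorem}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathbf H}
\newcommand{\wa}{\mathbf a}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}

\title[Persistent failure of vanishing viscosity selection]{Persistent failure of vanishing viscosity selection for Hamilton--Jacobi equations}
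\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the vanishing viscosity limit in the ergodic problem for a mechanical Hamiltonian with a space-time periodic potential. In every dimension $n\ge3$ we find an open set of potentials on which, outside countably many hypersurfaces, the limit fails to exist for a Cantor set of mean velocities. For these velocities the inviscid problem has a continuum of normalized solutions, and each of them is a subsequential limit. Hence neither genericity nor real analyticity of the potential guarantees selection. The proof uses a potential of the order of the viscosity, generated by the viscosity itself, as a control. We also give a real analytic counterexample for the stationary problem.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the selection of periodic solutions by vanishing viscosity. Given a potential $V$ on $\T^n\times\T$, where $\T=\R/\Z$, and a vector $P\in\R^n$, the ergodic problem is
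\begin{equation}\label{E0}\tag{E}
 \partial_tu+\tfrac12|P+Du|^2-V(x,t)=c_0\quad\text{in }\T^n\times\T .
\end{equation}
It has viscosity solutions for exactly one constant $c_0$, but they need not differ by constants. In contrast, for $\ep>0$ the problem
\begin{equation}\label{Ee}\tag{E$_\ep$}
 \partial_tu^\ep+\tfrac12|P+Du^\ep|^2-V(x,t)=\tfrac\ep2\Delta u^\ep+c_\ep\quad\text{in }\T^n\times\T
\end{equation}
has exactly one solution $(u^\ep,c_\ep)$ with $u^\ep(0,0)=0$. The field $P+Du^\ep$ is a time-periodic solution of the forced Burgers equation with mean velocity $P$. It is classical that $u^\ep$ depends continuously on $(\ep,P,V)$, that $c_\ep\to c_0$, that $\{u^\ep\}_{0<\ep\le1}$ is precompact in the uniform topology, and that its limit points as $\ep\to0$ solve \eqref{E0}; see \cite{JKM,ISM}. The selection problem, which goes back to Jauslin, Kreiss and Moser \cite{JKM}, asks \emph{whether the whole family $u^\ep$ converges}.

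Bessi \cite{Bessi} obtained convergence in one dimension under hyperbolicity and nondegeneracy assumptions. In higher dimensions, Anantharaman, Iturriaga, Padilla and S\'anchez-Morgado \cite{AIPS} and Guerra and S\'anchez-Morgado \cite{GSM} treated Aubry sets made of finitely many hyperbolic orbits, one of which is singled out by a second-order quantity. Anantharaman \cite{An} showed, for a related discrete model, that limit measures optimize a combination of entropy and Lyapunov exponents. Recently Liu, Tran and Yu \cite{LTY} proved that convergence can fail, by constructing a particular one-dimensional potential of class $C^3$. See \cite{MNT} for related selection problems.

A specially built potential leaves open whether selection holds for \emph{generic} potentials, or for \emph{real analytic} ones. There are reasons to expect both. For fixed $P$, a generic potential has a unique Mather measure \cite{Mane}, so \eqref{E0} has a unique normalized solution and $u^\ep$ converges. Bernard and Contreras \cite{BC} proved that a generic potential has finitely many ergodic Mather measures for all $P$ simultaneously. Analyticity, in turn, rules out potentials that oscillate on infinitely many scales near a well. To our knowledge, both questions have been open. We answer both negatively in dimensions $n\ge3$.

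The \textbf{starting point} is an idea of Chen and Zhu \cite{CZ} for the vanishing discount problem. They add a potential of the same order as the discount and show that it acts on the limit through its averages against Mather measures. They then use it as a control that steers the limit to any prescribed solution. Equation \eqref{Ee} contains no such term, but the viscosity creates one: Gaussian fluctuations around minimizing orbits contribute a potential $\ep j$. We control its averages through $P$, and make them equal on two competing Mather measures. The competition is then decided by an entropy correction of size roughly $\ep/|\log\ep|$, which can be made to favour each measure in turn.

\subsection{Main Results}
A solution of \eqref{E0} is called \emph{normalized} if it vanishes at $(0,0)$. We say that $(V,P)$ is \emph{totally divergent} if \eqref{E0} has more than one normalized solution and every normalized solution is the uniform limit of $u^{\ep_k}$ for some sequence $\ep_k\to0$.

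\begin{Main}\label{T1}
Let $n\ge3$. There are a nonempty open set $\cU\subset C^4(\T^n\times\T)$ and a countable union $\cZ$ of relatively closed $C^1$ hypersurfaces of $\cU$ with the following property. For every $V\in\cU\setminus\cZ$ there is a Cantor set of vectors $P\in\R^n$ for which $(V,P)$ is totally divergent.
\end{Main}

\begin{Rem}
The vector $P$ must be allowed to depend on $V$: by the theorem of Ma\~n\'e quoted above, divergence at a fixed $P$ occurs only for a meagre set of potentials.
\end{Rem}

The set $\cZ$ stays small in finer topologies.

\begin{Main}\label{T2}
Let $n\ge3$ and let $X$ be a Fr\'echet space that is continuously and densely embedded in $C^4(\T^n\times\T)$. Examples are $C^k$ with $4\le k\le\infty$ and the space of real periodic entire functions. Then the conclusion of Theorem \ref{T1} holds for all $V$ in a residual subset of the nonempty open set $\cU\cap X$ of $X$.
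\end{Main}

For time-independent potentials, the potential of order $\ep$ can be prescribed explicitly. This gives an analytic counterexample for the stationary problem.

\begin{Main}\label{T3}
For every $n\ge3$ there are a real analytic $V:\T^n\to\R$ and $P\in\R^n$ such that the solutions of
\[
 \tfrac12|P+Du^\ep|^2-V=\tfrac\ep2\Delta u^\ep+c_\ep\quad\text{in }\T^n,\qquad u^\ep(0)=0,
\]
do not converge as $\ep\to0$.
\end{Main}

\begin{Rem}
We do not settle dimensions one and two, nor the stationary analytic problem with $P=0$. We do not claim that the example of Theorem \ref{T3} survives perturbation.
\end{Rem}

\begin{Rem}
Letting two ground states prevail alternately is the principle behind the divergent zero-temperature limits of van Enter and Ruszel \cite{vER}, Chazottes and Hochman \cite{CH}, and Coronel and Rivera-Letelier \cite{CR}. There the interaction is designed scale by scale. In Theorem \ref{T1} the potential is given, and only three components of $P$ are chosen.
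\end{Rem}

\subsection{Outline of the Proof}
In Section \ref{S2} we build potentials that confine minimizers to two separate systems of channels. Each system offers a choice between two displacements per period. The channels are in the spirit of Hedlund \cite{He}, and the wells joining them come from the anti-integrable limit of Aubry and Abramovici \cite{AA}.

In Section \ref{S3} we code each system by binary sequences. Its principal eigenvalue is expressed, up to an error $O(\ep^{1/8})$, by the pressure of $-(f+\ep j)/\ep$ plus a term linear in $P$. Here $f$ is the action and $j$ is the potential generated by the viscosity.

In Section \ref{S4} we show that the ground states are Sturmian, and estimate the entropy correction. Its product with $|\log\ep|$ tends to infinity at the right end of a rational locking interval. At an irrational slope this product is bounded above along a sequence.

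In Section \ref{S5} we use an adjoint eigenmeasure to show that the system with the larger eigenvalue determines the limit. A nested choice of $P$ then proves Theorems \ref{T1} and \ref{T2}. The proof of Theorem \ref{T3} comes last and is independent of the rest.

\section{Construction of the Potentials and Kernel Estimates}\label{S2}

For $x,y\in\R^n$ let $S(x,y)$ be the minimum of $\int_0^1\big(\frac12|\dot\gamma|^2+V(\gamma,t)\big)dt$ over paths from $x$ to $y$, and put $S_P(x,y)=S(x,y)-P\cdot(y-x)$. A solution of \eqref{E0} is determined by its trace at $t=0$, again written $u$, and this trace satisfies
\begin{equation}\label{LO}
 u(y)-c_0=\min_{x\in\R^n}\big[u(x)+S_P(x,y)\big].
\end{equation}
Let $k_\ep(x,y)$ be the fundamental solution of $\partial_t\varphi=\frac\ep2\Delta\varphi-V\varphi/\ep$ from $(x,0)$ to $(y,1)$. By the Hopf--Cole transformation, $\psi=e^{-u^\ep(\cdot,0)/\ep}$ and $\Lambda=e^{c_\ep/\ep}$ satisfy
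\begin{equation}\label{HC}
 \Lambda\psi(y)=\int_{\R^n}k_\ep(x,y)\,e^{P\cdot(y-x)/\ep}\,\psi(x)\,dx .
\end{equation}

\subsection{Wells and Channels}
Let $b=1/100$, and let $B\subset\R^n$ be the closed ball of radius $b$ about $0$. For $\sigma\in\{0,1\}$ set
\[
 z_1=0,\quad v_{1,\sigma}=\sigma e_1,\qquad z_2=\tfrac12e_2,\quad v_{2,\sigma}=e_3+\sigma e_2 .
\]
The \emph{wells} are the sets $B_i=z_i+B+\Z^n$, $i=1,2$. An \emph{$i$-edge} with letter $\sigma$ is a pair
\[
 (x,y)=(z_i+k+\xi,\ z_i+k+v_{i,\sigma}+\eta),\qquad k\in\Z^n,\quad \xi,\eta\in B,
\]
and for such a pair we write $S_{i,\sigma}(\xi,\eta)=S(x,y)$. Put $\Pi_i=e_i\otimes e_i$ and $A_i=K\Pi_i+K^2(I-\Pi_i)$. The number $K$ is large and depends only on $n$. The constants in $O(1)$ and $O(1/K)$ depend only on $n$. Other constants may depend on $K$ and $V$.

\begin{Pro}\label{model}
For every large $K$ there are a smooth potential $V_0$, an open neighbourhood $\cU_0$ of $V_0$ in $C^4$, a periodic function $W\ge0$ with $W(0)=0$, and $M_1>0$, such that the following hold for $V\in\cU_0$ and $|P|\le1$.
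\begin{enumerate}[\rm(i)]
\item Every edge is joined by a unique minimizer $\gamma$, and $D^2V(x,t)\ge-I/K$ when $|x-\gamma(t)|\le b$. The function $S_{i,\sigma}$ is $C^3$, and
\begin{equation}\label{Sform}
 \big\|S_{i,\sigma}(\xi,\eta)-\tfrac12A_i\xi\cdot\xi-\tfrac12|v_{i,\sigma}+\eta-\xi|^2\big\|_{C^2(B\times B)}\le1/K.
\end{equation}
For $V=V_0$ we have $D^2V(\gamma(t),t)=\delta(t)A_i$, with the same scalar function $\delta$ for all edges.
\item $S_P(x,y)\le W(x)+4$ on edges, and $S_P(x,y)\ge W(x)+5$ for all other pairs $x,y\in B_1\cup B_2$.
\item $|\min_{k\in\Z^n}S_P(x+k,y)-W(x)|\le M_1$ for all $x,y$, and $W>4M_1$ outside the interior of $B_1\cup B_2$.
\end{enumerate}
\end{Pro}

\begin{proof}
\textbf{Step 1.} Consider the segments $t\mapsto z_i+k+tv_{i,\sigma}$, $0\le t\le1$. Two of them are at least $10b$ apart at time $t$, unless they share their initial point and $t<10b$, or share their final point and $t>1-10b$. (For different $i$, either $x_2$ or $x_2-x_3$ differs by $\frac12$ modulo $1$.) Let $d(x,t)$ be the distance from $x$ to the positions of all segments at time $t$. It follows that a path between two wells along which $d<5b$ joins the two ends of an edge.

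Choose a smooth $\zeta:\T^n\times\T\to[0,1]$ with $\zeta=0$ on $\{d\le3b\}$ and $\zeta=1$ on $\{d\ge4b\}$. Let $M=10^8$, and let $S^M$ be the minimal action for the potential $M\zeta$. Then
\[
 \tfrac12|x-y|^2\le S^M(x,y)\le\tfrac12|x-y|^2+M,
\]
with equality on the left for edges. A path joining any other pair in $B_1\cup B_2$ crosses the region $\{4b\le d\le5b\}$. During the crossing, $\int(|\dot\gamma|+2)\,dt\ge b$ and $\frac12|\dot\gamma|^2+M\ge\sqrt M(|\dot\gamma|+2)$. Hence $S^M\ge100$ for such pairs, and $S^M-|x-y|\ge S^M-\sqrt{2S^M}\ge80$.

\textbf{Step 2.} Let $M_1=M+2n+1$, and assume $Kb^2/2>4M_1$. Take a smooth periodic $W$ with $W(z_i+\xi)=\frac12A_i\xi\cdot\xi$ for $|\xi|\le4b$ and $W\ge Kb^2/2$ outside the wells. Set
\[
 V_0(x,t)=M\zeta(x,t)+\delta(t)W(x),
\]
where $\delta\ge0$ is smooth on $\T$, is supported in $(0,t_0)$, and has integral $1$.

If $V\ge-1$, then $S_P(x,y)\ge\frac12|x-y|^2-|x-y|-1$. So the lower bounds in (ii) and (iii) are automatic when $|x-y|\ge R$, for some $R\ge n$ independent of $t_0$. For $|x-y|\le R$, minimizers are bounded in $H^1$ independently of $t_0$, and on such paths $\int\delta\,W(\gamma)\,dt-W(x)$ is at most $C\sqrt{t_0}$ in absolute value. Therefore
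\[
 |S(x,y)-W(x)-S^M(x,y)|\le C\sqrt{t_0}+\|V-V_0\|_\infty .
\]
This gives (ii) and (iii) when $t_0$ and $\cU_0$ are small.

\textbf{Step 3.} For an edge, compare a minimizer $\gamma$ with the straight path $\gamma_0$. We get $\frac12\int|\dot\gamma-\dot\gamma_0|^2\le C\sqrt{t_0}+2\|V-V_0\|_\infty$. So $\gamma$ stays within $2b$ of the corresponding segment. Within $3b$ of that segment, $V_0(\cdot,t)$ is quadratic with Hessian $\delta(t)A_i\ge0$. For small $\cU_0$ we thus have $D^2V\ge-I/K$ there, and the action is uniformly convex on the paths in this tube with given ends. The minimizer is therefore unique and nondegenerate. By the implicit function theorem, $S_{i,\sigma}$ is $C^3$, and its derivatives up to order two are $C^1$ functions of $(\xi,\eta,V)$. For $V=V_0$ it is a quadratic polynomial, so the uniform convergence of Step 2 as $t_0\to0$ holds in $C^2$. Choosing first $t_0$ and then $\cU_0$ gives \eqref{Sform}.
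\end{proof}

From now on, and until Subsection \ref{Sstat}, we assume $V\in\cU_0$.

\subsection{The Kernel on an Edge}
Let $X$ be a standard Brownian bridge in $\R^n$ on $[0,1]$, and let $\gamma_0$ be the straight path from $x$ to $y$. The Feynman--Kac formula reads
\[
 k_\ep(x,y)=(2\pi\ep)^{-n/2}e^{-|x-y|^2/2\ep}\ \E\exp\Big(-\frac1\ep\int_0^1V(\gamma_0+\sqrt\ep X,t)\,dt\Big).
\]
Schilder's theorem and Varadhan's lemma \cite{DZ} apply to this expectation. They apply locally uniformly in $(x,y)$, because the integral is uniformly Lipschitz in $(x,y)$. Hence
\begin{equation}\label{LD}
 -\ep\log k_\ep\to S\ \text{ locally uniformly},\qquad
 k_\ep\le(2\pi\ep)^{-n/2}e^{(\|V\|_\infty-|x-y|^2/2)/\ep}.
\end{equation}
The next lemma is the usual Laplace expansion on Wiener space.

\begin{Lem}\label{kernel}
Uniformly on edges, $k_\ep=(2\pi\ep)^{-n/2}\,\Theta\,e^{-S/\ep}\,(1+O(\sqrt\ep))$, where
\begin{equation}\label{amp}
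 \Theta(x,y)=\E\exp\Big(-\frac12\int_0^1D^2V(\gamma,t)X\cdot X\,dt\Big)=\det(-D_xD_yS)^{1/2}.
\end{equation}
\end{Lem}

\begin{proof}
Shift the bridge by $\gamma-\gamma_0$. The Cameron--Martin formula and the equation $\ddot\gamma=DV(\gamma,t)$ give $k_\ep=(2\pi\ep)^{-n/2}e^{-S/\ep}\,\E e^{-R(\sqrt\ep X)/\ep}$, with
\[
 R(h)=\int_0^1\big[V(\gamma+h,t)-V(\gamma,t)-DV(\gamma,t)\cdot h\big]dt .
\]
The event $\sqrt\ep\|X\|_\infty\ge b$ contributes $O(e^{-c/\ep})$, by the large deviation upper bound and uniqueness of the minimizer. Off this event, $R(\sqrt\ep X)/\ep$ and $\frac12\int D^2V(\gamma,t)X\cdot X$ are both at least $-\|X\|_\infty^2/K$, and they differ by at most $C\sqrt\ep\|X\|_\infty^3$. Since $\|X\|_\infty$ has Gaussian tails and $K$ is large, the expansion follows.

By the Gelfand--Yaglom formula \cite{GY}, the expectation in \eqref{amp} equals $\det J(1)^{-1/2}$, where $\ddot J=D^2V(\gamma,t)J$, $J(0)=0$, $\dot J(0)=I$. Finally $-D_xS=\dot\gamma(0)$, so $-D_xD_yS=J(1)^{-1}$.
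\end{proof}

\section{Symbolic Coding and the Potential Generated by the Viscosity}\label{S3}

In this section and the next we fix $i$ and omit it from the notation. In particular $e=e_i$. Let $\tau$ be the shift on $\{0,1\}^\Z$. A function of $w$ is \emph{H\"older} if, for some $\vartheta<1$, it changes by at most $C\vartheta^k$ when $w$ is modified outside $[-k,k]$.

\subsection{Coding of Orbits and an Exchange Inequality}
For $s\in[0,1]$ put $S_s=(1-s)S_0+sS_1$. Given a sequence $s\in[0,1]^\Z$ and $1\le N\le\infty$, consider
\begin{equation}\label{EL}
 D_2S_{s_{k-1}}(\xi_{k-1},\xi_k)+D_1S_{s_k}(\xi_k,\xi_{k+1})=0\quad(|k|<N),\qquad \xi_k=0\quad(|k|\ge N).
\end{equation}
By \eqref{Sform}, the equation at site $k$ has the form $\xi_k=-A^{-1}\Psi_k(\xi_{k-1},\xi_k,\xi_{k+1})$ with $\|\Psi_k\|_{C^1}=O(1)$. This defines a contraction of $B^\Z$ with ratio at most $\frac12$. So there is a unique solution $\xi^N(s)$, and it satisfies $A\xi_k=O(1)$ and $\xi_k=O(1/K)$. Iterating the contraction also gives \emph{locality}: two sequences in $B$ that satisfy the same equations at all sites of $[k-m,k+m]$ differ by at most $2^{-m}$ at $k$. We write $\xi(s)=\xi^\infty(s)$.

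Let $\HH$ be the Hessian of $\sum_kS_{s_k}(\xi_k,\xi_{k+1})$ at the solution, with respect to a finite interval of variables. It is block tridiagonal. Its diagonal blocks are $H_k=A+O(1)$, and its $(k,k+1)$ block is $-C_k$, where $C_k=-D_1D_2S_{s_k}=I+O(1/K)$. In particular $\HH\ge\frac K2I$. Gaussian elimination from the left produces the matrices
\begin{equation}\label{Schur}
 R_k=H_k-C_{k-1}^{\mathsf T}R_{k-1}^{-1}C_{k-1},\qquad T_k=R_k^{-1}C_k,
\end{equation}
starting with $R_k=H_k$ at the first site. They satisfy
\[
 \det\HH=\prod_k\det R_k,\qquad R_k=A+O(1),\qquad KT_k=\Pi+O(1/K).
\]
The recursion \eqref{Schur} is a contraction near $A$. Hence along $\xi(w)$, $w\in\{0,1\}^\Z$, it has a unique bi-infinite solution near $A$, which the finite ones approach exponentially fast. Using this solution, define
\[
 f(w)=S_{w_0}(\xi_0(w),\xi_1(w)),\qquad j(w)=-\tfrac12\log\det T_0(w).
\]
Both functions are H\"older, by locality and because $S_\sigma\in C^3$. Moreover,
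\begin{equation}\label{fsize}
 f(w)=\tfrac12|v_0|^2+\tfrac12w_0+O(1/K).
\end{equation}

The next lemma replaces the crossing lemma of Aubry and Le Daeron \cite{AL}. It holds for all $V\in\cU_0$ because the direction $e$ is much softer than the others.

\begin{Lem}\label{exchange}
Let $l\ge1$. Suppose that $w$ and $w'$ read $0\wa0$ and $1\wa1$, respectively, at the sites $0,\dots,l$, where $\wa$ is a possibly empty word. Let $\bar w,\bar w'$ be obtained from $w,w'$ by exchanging their letters at all sites $k>0$. Then
\[
 \sum_{k\in\Z}\big[f(\tau^kw)+f(\tau^kw')-f(\tau^k\bar w)-f(\tau^k\bar w')\big]\ge\tfrac12(2K)^{-l}.
\]
\end{Lem}

\begin{proof}
For $\alpha,\beta\in[0,1]$ let $s_k=w_k+\alpha(w'_k-w_k)$ if $k\le0$, and $s_k=w_k+\beta(w'_k-w_k)$ if $k>0$. For finite $N>l$ put
\[
 E(\alpha,\beta)=\sum_{k=-N}^{N-1}S_{s_k}\big(\xi^N_k(s),\xi^N_{k+1}(s)\big).
\]
This is the critical value of a function that is affine in $(\alpha,\beta)$. Hence $\partial_\alpha\partial_\beta E=g\cdot y$ with $y=-\HH^{-1}g'$. Here $g$ and $g'$ are the gradients in $\xi$ of $\sum(w'_k-w_k)(S_1-S_0)(\xi_k,\xi_{k+1})$, summed over $k\le0$ and over $k\ge l$ respectively.

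By \eqref{Sform}, $D(S_1-S_0)=(-e,e)+O(1/K)$. So all entries of $g$ and $g'$ are $O(1)$. The vector $g$ vanishes at sites $k>1$, and $g_1=e+O(1/K)$. The vector $g'$ vanishes at sites $k<l$, and $g'_l=-e+O(1/K)$.

Diagonal dominance gives $\max_k|y_k|=O(1/K)$. Row $l$ of the system then gives $Ay_l=e+O(1/K)$, so $Ky_l=e+O(1/K)$. For $k<l$, elimination gives $y_k=T_ky_{k+1}$. A matrix $\Pi+O(1/K)$ preserves the cone $\{v:|v-\Pi v|\le e\cdot v\}$, and on this cone it multiplies $e\cdot v$ by at least $\frac12$. Therefore $y_1$ lies in the cone and $e\cdot y_1\ge(2K)^{-l}$. Since $|y_k|\le(2/K)^{1-k}|y_1|$ for $k\le0$, we obtain
\[
 \partial_\alpha\partial_\beta E=(1+O(1/K))\,e\cdot y_1\ge\tfrac12(2K)^{-l}.
\]
The same lower bound follows for $E(0,0)+E(1,1)-E(0,1)-E(1,0)$. By locality, the $k$-th term of this combination is at most $C2^{-|k|}$ in absolute value, uniformly in $N$, and it converges as $N\to\infty$. This proves the lemma.
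\end{proof}

\subsection{The Eigenvalue of One System}
Restricting \eqref{HC} to $i$-edges gives an operator on $C(B)$,
\[
 \cK_i\varphi(\eta)=\sum_{\sigma=0,1}\int_Bk_\ep(z+\xi,z+v_\sigma+\eta)\,e^{P\cdot(v_\sigma+\eta-\xi)/\ep}\,\varphi(\xi)\,d\xi .
\]
Its kernel is continuous and positive. By the Krein--Rutman theorem, its spectral radius $\Lambda_i=\Lambda_i(\ep,P)>0$ satisfies $\cK_i^*\pi_i=\Lambda_i\pi_i$ for a probability measure $\pi_i$. Comparison of kernels shows that $\Lambda_i$ is continuous in $P$.

The \emph{pressure} of a H\"older function $g$ is
\[
 \cP(g)=\lim_{N\to\infty}\frac1N\log\sum_{w_0,\dots,w_{N-1}}\exp\sum_{k=0}^{N-1}g(\tau^kw),
\]
where each word is extended arbitrarily to a bi-infinite sequence.

\begin{Pro}\label{pressure}
As $\ep\to0$,
\[
 \log\Lambda_i=\cP\Big(-\frac{f-P\cdot v_{w_0}+\ep j}{\ep}\Big)+O(\ep^{1/8}).
\]
\end{Pro}

\begin{proof}
The kernel of $\cK_i^N$ grows at the exponential rate $\log\Lambda_i$. It is a sum, over words of length $N$, of integrals over $B^{N-1}$. Factors that are bounded above and below independently of $N$ and of the word can be ignored, even if they depend on $\ep$. So for each word we may choose an extension $w$ and move the two endpoints to $\xi_0(w)$ and $\xi_N(w)$.

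Apply Lemma \ref{kernel}, substitute $\xi_k=\xi_k(w)+\sqrt\ep\,y_k$ for $0<k<N$, and expand around $y=0$. The linear terms of the action vanish by \eqref{EL}. Up to a negligible factor and a factor $e^{O(N\sqrt\ep)}$, the integral becomes
\[
 \exp\Big(-\frac1\ep\sum_k\big(f(\tau^kw)-P\cdot v_{w_k}\big)\Big)\,
 \frac{\prod_k(\det C_k)^{1/2}}{(\det\HH)^{1/2}}\ \E\big[\mathbf 1_\Omega(Y)\,e^{r(Y)}\big].
\]
Here $Y$ is a centred Gaussian vector with covariance $\HH^{-1}$, $\Omega$ is the rescaled domain, and $r$ collects the remainders. The middle factor equals $\exp(-\sum_kj(\tau^kw))$ up to a negligible factor.

The Hessians $D^2S_\sigma$ are Lipschitz and have oscillation $O(1/K)$, and $\log\Theta$ is Lipschitz. So for small $\ep$,
\begin{align*}
 |r(y)|&\le\sum_k\Big[\min\big(C\sqrt\ep|y_k|^3,|y_k|^2\big)+C\sqrt\ep|y_k|\Big]\\
 &\le CN\ep^{1/8}+5\sum_k\big(|y_k|-\ep^{-1/8}\big)_+^2 .
\end{align*}
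Let $Y'$ be centred Gaussian with covariance $\frac2KI\ge\HH^{-1}$. It has the law of $Y$ plus an independent centred Gaussian vector. The last bound is convex in $y$, so Jensen's inequality gives, for small $\ep$,
\[
 \E\big[\mathbf 1_\Omega e^{r}\big]\le e^{CN\ep^{1/8}}\prod_k\E\exp\Big(5\big(|Y'_k|-\ep^{-1/8}\big)_+^2\Big)\le e^{CN\ep^{1/8}}(1+\ep)^N .
\]
On the other hand, $\Omega$ contains the symmetric convex set $\{\max_k|y_k|\le\ep^{-1/8}\}$. By Anderson's inequality \cite{And}, $Y$ lies in such a set with at least the same probability as $Y'$. Hence $\E[\mathbf 1_\Omega e^r]\ge e^{-CN\ep^{1/8}}(1-\ep)^N$. Summing over words completes the proof.
\end{proof}

\section{Sturmian Ground States and the Entropy Correction}\label{S4}

\subsection{Ground States}
For $\rho\in[0,1]$ and $x\in\T$ let
\[
 w^{\rho,x}_k=\lfloor(k+1)\rho+x\rfloor-\lfloor k\rho+x\rfloor .
\]
Let $\mu_\rho$ be the law of $w^{\rho,x}$ for uniformly distributed $x$, and let $\cW_\rho$ be the set of finite words occurring in these sequences. Each such word has positive $\mu_\rho$-measure. A set of words that is closed under taking factors is \emph{balanced} if it contains no pair $0\wa0$, $1\wa1$. We use three classical facts; see \cite{MH} and \cite[Chapter 2]{Lo}.
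\begin{enumerate}[\rm(S1)]
\item A balanced set contains at most $N+1$ words of length $N$.
\item $\cW_\rho$ is balanced. If $\rho$ is irrational, it contains exactly $N+1$ words of length $N$.
\item A nonempty subshift whose words form a balanced set carries exactly one invariant probability measure, and this measure is some $\mu_\rho$.
\end{enumerate}
Directly from the definition, for $k\ge1$,
\begin{equation}\label{couple}
 \big|\{x:\ w^{\rho,x}\ne w^{\rho',x}\text{ somewhere in }[-k,k]\}\big|\le Ck^2|\rho-\rho'| .
\end{equation}
In particular, the average
\[
 \chi(\rho)=\int j\,d\mu_\rho
\]
is continuous in $\rho$.

For $p\in\R$ let $m(p)$ be the minimum of $\int(f-pw_0)\,d\mu$ over invariant probability measures. The Ma\~n\'e--Conze--Guivarc'h lemma \cite{Bo2} provides a H\"older function $\phi_p$ such that
\[
 f_p:=f-pw_0-m(p)+\phi_p-\phi_p\circ\tau\ \ge0 .
\]
Its H\"older exponent and norm can be taken locally uniform in $p$. The minimizing measures are those on whose support $f_p$ vanishes.

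The sum in Lemma \ref{exchange} is unchanged if $f$ is replaced by $f_p$, and its $k$-th term is then at most $C\vartheta^{|k|}$ in absolute value. Since $f_p\ge0$, there is $L\ge1$, independent of $l,w,w'$, such that
\begin{equation}\label{gap}
 \sum_{|k|\le Ll}\big[f_p(\tau^kw)+f_p(\tau^kw')\big]\ge\tfrac14(2K)^{-l}
\end{equation}
whenever $w,w'$ are as in that lemma. The following consequence parallels known results for twist maps \cite{AL,Mather} and for the doubling map \cite{Bo1}.

\begin{Lem}\label{stair}
For each $p$ the minimizing measure is unique and has the form $\mu_{\rho(p)}$. The function $\rho(\cdot)$ is continuous and nondecreasing. It takes every value in $(0,1)$, and takes each irrational value once. If $\rho(p)\in[\frac14,\frac34]$, then $p=\frac12+O(1/K)$ and $m(p)=\frac12|v_0|^2+O(1/K)$.
\end{Lem}

\begin{proof}
By \eqref{gap}, the subshift of sequences along which $f_p$ vanishes is balanced, so (S3) gives the first claim. By uniqueness, the concave function $m$ is differentiable with $m'=-\rho$. This gives continuity and monotonicity. Clearly $\rho(p)\to0$ as $p\to-\infty$ and $\rho(p)\to1$ as $p\to+\infty$. The last claim follows from \eqref{fsize} by comparing $\mu_{\rho(p)}$ with $\mu_0$ and $\mu_1$.

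Let $\rho=\rho(p)$ be irrational, and fix $k_0$. By (S1), (S2) and \eqref{couple}, the sets $\cW_{\rho'}$ and $\cW_\rho$ have the same words of length $2k_0+1$ when $\rho'$ is close to $\rho$. Since $f_p$ is H\"older and vanishes on the support of $\mu_\rho$, \eqref{couple} gives
\[
 \int f_p\,d\mu_{\rho'}\le C\sum_{k>k_0}\vartheta^kk^2\,|\rho'-\rho| .
\]
So this integral is $o(|\rho'-\rho|)$. If also $\rho(p')=\rho$, minimality at $p'$ says that the integral is at least $(p'-p)(\rho'-\rho)$. Letting $\rho'\to\rho$ from both sides gives $p'=p$.
\end{proof}

\subsection{Two Estimates for the Correction}
Define
\[
 \cE(\ep,p)=\cP(-f_p/\ep-j)+\chi(\rho(p)).
\]
This quantity is bounded, and it does not depend on the choice of $\phi_p$. With the index $i$ restored, Proposition \ref{pressure} becomes
\begin{equation}\label{expansion}
 \log\Lambda_i=\frac{P\cdot v_{i,0}-m_i(P_i)}{\ep}-\chi_i(\rho_i(P_i))+\cE_i(\ep,P_i)+O(\ep^{1/8}).
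\end{equation}

\begin{Lem}\label{lower}
Let $\rho\in(0,1)$ be rational, and let $p$ be the largest number with $\rho(p)=\rho$. Then $|\log\ep|\,\cE(\ep,p)\to+\infty$ as $\ep\to0$.
\end{Lem}

\begin{proof}
Write $\rho=r/q$ in lowest terms. As $p'\downarrow p$, the slope $\rho(p')$ tends to $\rho$ from strictly above. So $w^{\rho(p'),0}$ converges to the sequence $w^*$ of increments of
\[
 k\mapsto\big\lfloor(kr-\mathbf 1_{k<0})/q\big\rfloor .
\]
Take for $\phi_p$ a uniform limit of functions $\phi_{p'}$. Then $f_p$ vanishes along the orbit of $w^*$.

Let $N$ be a multiple of $q$. For each integer $h\ge1$ choose $t_h\in\{2Nh+qs:0\le s<N/q\}$, and let $w$ be the sequence of increments of
\[
 k\mapsto\big\lfloor\big(kr+\#\{h:t_h\le k\}\big)/q\big\rfloor .
\]
Its letters are $0$ or $1$, since $r+1\le q$. As $k$ runs through $q$ consecutive integers, $kr$ runs through all residues modulo $q$. Hence different choices of $t_1,\dots,t_h$ give different words on $[0,2N(h+1))$. There are $(N/q)^h$ such choices.

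A window of length $N$ contains at most one $t_h$, and on such a window $w$ agrees with a shift of $w^*$. Therefore $f_p\le C\vartheta^{N/2}$ along $w$. Between $t_h$ and $t_{h+1}$, the sequence $w$ agrees with a shift of the periodic sequence $w^{\rho,0}$. So the sum of $j-\chi(\rho)$ over this stretch is bounded independently of $N$. Keeping only these words in the pressure, we get
\[
 \cE(\ep,p)\ge\frac{\log(N/q)-C}{2N}-\frac{C\vartheta^{N/2}}\ep .
\]
Take the least $N$ with $\vartheta^{N/2}\le\ep^2$. It is comparable to $|\log\ep|$, and the claim follows.
\end{proof}

\begin{Lem}\label{upper}
If $\rho=\rho(p)$ is irrational, then $\liminf_{\ep\to0}|\log\ep|\,\cE(\ep,p)<+\infty$.
\end{Lem}

\begin{proof}
Let $r/q$ be a convergent of $\rho$, so that $|\rho-r/q|<q^{-2}$. Below, $c$ and $C$ do not depend on $q$. We make three observations.

First, a word of length $q$ in $\cW_\rho$ has at most $7$ extensions to the right to a word of length $2q$ in $\cW_\rho$. Indeed, any $q$ consecutive points $-k\rho\in\T$ lie within $1/q$ of the $q$ different points of a coset of $\frac1q\Z$. The first $q$ letters of $w^{\rho,x}$ determine which of the arcs cut out by $-k\rho$, $0\le k\le q$, contains $x$. This arc has length at most $3/q$, so it contains at most $6$ of the next $q$ points.

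Second, $x\mapsto j(w^{\rho,x})$ has bounded variation. It is a sum over $k\ge0$ of step functions of size $C\vartheta^k$ with at most $2k+2$ steps. By the Denjoy--Koksma inequality, the sum of $j$ over $q$ consecutive shifts of $w^{\rho,x}$ is within $C$ of $q\chi(\rho)$.

Third, a word outside $\cW_\rho$ contains a factor $0\wa0$ with $1\wa1\in\cW_\rho$, or a factor $1\wa1$ with $0\wa0\in\cW_\rho$. To see this, add to $\cW_\rho$ a shortest factor that is not in it. By (S1) and (S2), the resulting set is not balanced.

Now cut a word of length $Nq$ into $N$ blocks of length $q$. Call the junction of two adjacent blocks \emph{good} if their concatenation is in $\cW_\rho$, and \emph{bad} otherwise. The sum of $j-\chi(\rho)$ over the $q$ sites centred at a junction is at least $-C$ if the junction is good. This follows from the second observation, since $q\vartheta^{q/2}$ is bounded. For a bad junction the sum is at least $-Cq$.

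At a bad junction, use the third observation and apply \eqref{gap} with one of the two sequences in the support of $\mu_\rho$. The sum of $f_p$ within distance $3Lq$ of the junction is then at least $\frac14(2K)^{-2q}$. These windows have bounded overlap. So the total sum of $f_p$ is at least $c(2K)^{-2q}$ times the number of bad junctions, up to a boundary term independent of $N$.

Sum over the blocks one at a time, using the first observation. We obtain
\[
 e^{q\cE(\ep,p)}\le7e^C+2^qe^{Cq}\exp\big(-c(2K)^{-2q}/\ep\big).
\]
For $\ep=(2K)^{-3q}$ the right side is bounded as $q\to\infty$, and $|\log\ep|=3q\log(2K)$.
\end{proof}

\section{Selection of Limits and Proofs of the Theorems}\label{S5}

\subsection{A Criterion for the Selected Solution}
Let $I_i^0=\{p:\frac14<\rho_i(p)<\frac34\}$. For $(p_1,p_2)\in I_1^0\times I_2^0$ put
\begin{equation}\label{Pchoice}
 P=\big(p_1,\ p_2,\ m_2(p_2)-m_1(p_1),\ 0,\dots,0\big).
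\end{equation}
By Lemma \ref{stair}, the first three entries are $\frac12+O(1/K)$, so $|P|\le1$. The third entry is chosen so that $\bar m=m_i(p_i)-P\cdot v_{i,0}$ is the same for $i=1,2$. Let $\nu_i$ be the image of $\mu_{\rho_i(p_i)}$ under $w\mapsto z_i+\xi_0(w)$, and set
\[
 \ell(u)=\int u(\cdot,0)\,d\nu_2-\int u(\cdot,0)\,d\nu_1 .
\]

Given a solution $u$ of \eqref{E0}, call a pair $(x,y)$ \emph{calibrated} if $x$ attains the minimum in \eqref{LO}. A \emph{chain} is a sequence whose consecutive pairs are calibrated. If $(x_k)$ is a chain for $u$ and $u'$ is another solution, then \eqref{LO} shows that
\begin{equation}\label{mono}
 (u'-u)(x_k)\ \text{ is nonincreasing in }k .
\end{equation}
Part (iii) below is the analogue here of the comparison through Mather measures in \cite{CZ}.

\begin{Lem}\label{chains}
Let $P$ be given by \eqref{Pchoice} and let $u$ solve \eqref{E0}.
\begin{enumerate}[\rm(i)]
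\item If $(x,y)$ is calibrated, then $x$ is interior to $B_1\cup B_2$. If moreover $x,y\in B_i$, then $(x,y)$ is an edge. There cannot be calibrated pairs both in $B_1\times B_2$ and in $B_2\times B_1$.
\item $c_0=-\bar m$. Every one-sided infinite chain in $B_i$ is equidistributed modulo $\Z^n$ with respect to $\nu_i$.
\item $\ell$ is injective on normalized solutions.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) By Proposition \ref{model}(iii), $u-c_0$ is within $M_1$ of $\min(u+W)$, so the oscillation of $u$ is at most $2M_1$. For a calibrated pair, $u(x)+W(x)-M_1\le u(0)+M_1$. Thus $W(x)\le4M_1$, and $x$ is interior to a well. If $x,y\in B_i$, some integer translate of $x$ forms an edge with $y$. By Proposition \ref{model}(ii), $(x,y)$ is then itself an edge. If $x\in B_1$ and $y\in B_2$, the same bounds give
\[
 u(y')-c_0\le u(x)+W(x)+4<u(y)-c_0\qquad\text{for all }y'\in B_1.
\]
So $\max_{B_1}u<\max_{B_2}u$. A calibrated pair in $B_2\times B_1$ would give the opposite inequality.

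(ii) Each inner point $x_k$ of a chain minimizes $S_P(x_{k-1},\cdot)+S_P(\cdot,x_{k+1})$. So a chain in $B_i$, with letters $w$, satisfies the equations in \eqref{EL} at its inner sites. By locality, if the chain is one-sided infinite then it is asymptotic to $z_i+\xi_k(w)$ modulo $\Z^n$. The mean of $S_P$ along it is $-c_0$. Hence every limit $\mu$ of the empirical measures of $w$ satisfies
\[
 \int(f_i-P\cdot v_{i,w_0})\,d\mu=-c_0.
\]
Every point is the end of a backward infinite chain, and by (i) such a chain eventually stays in one $B_i$. This gives $-c_0\ge\bar m$. Conversely, integrate the inequality $u(y)-c_0\le u(x)+S_P(x,y)$ along the orbits $\xi(w)$ against $\mu_{\rho_i(p_i)}$. This gives $-c_0\le\bar m$. So every $\mu$ as above is minimizing, and equals $\mu_{\rho_i(p_i)}$.

(iii) Apply \eqref{mono} and (ii) to a backward chain from an arbitrary point. We get $u'-u\le\max_i\int(u'-u)\,d\nu_i$, and the same with $u$ and $u'$ exchanged. If $\ell(u)=\ell(u')$, then $u'-u$ is therefore constant.
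\end{proof}

We say that \emph{system $1$ prevails} at $\ep$ if $\log\Lambda_1-\log\Lambda_2>\ep$, and symmetrically for system $2$.

\begin{Pro}\label{criterion}
Let $P$ be given by \eqref{Pchoice}. If each system prevails at arbitrarily small values of $\ep$, then $(V,P)$ is totally divergent.
\end{Pro}

\begin{proof}
Take a sequence $\ep\to0$ along which system $1$ prevails and $u^\ep\to u$. We show that $u$ maximizes $\ell$ among all solutions.

By \eqref{HC}, $\cK_1\psi\le\Lambda\psi$ on $z_1+B$. Integrating against $\pi_1$ gives $\Lambda_1\le\Lambda$. Hence $\Lambda-\Lambda_2\ge(1-e^{-\ep})\Lambda$, and $\ep\log(\Lambda-\Lambda_2)\to c_0$. Also $\ep\log\Lambda_2\to-\bar m=c_0$ by \eqref{expansion}.

On $z_2+B$ write \eqref{HC} as $\Lambda\psi=\cK_2\psi+g$. Here $g$ is the integral over those $x$ that lie outside the two balls $z_2-v_{2,\sigma}+B$. Fix $N$, apply $\cK_2^N$, and integrate against the adjoint measure $\pi_2$:
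\[
 \int\cK_2^Ng\,d\pi_2=\Lambda_2^N(\Lambda-\Lambda_2)\int\psi\,d\pi_2 .
\]
So $\cK_2^Ng\ge\Lambda_2^N(\Lambda-\Lambda_2)\psi$ at some point. Take $-\ep\log$ of this inequality and pass to the limit using \eqref{LD}. We obtain points $x_{-1},x_0,\dots,x_N$ such that
\[
 u(x_{-1})+\sum_{k=-1}^{N-1}S_P(x_k,x_{k+1})\le u(x_N)-(N+1)c_0 .
\]
Here $x_0\in z_2+B$, the points $x_1,\dots,x_N$ lie in $B_2$, and $x_{-1}$ is not interior to either of the two balls. By \eqref{LO}, these points form a chain. By Lemma \ref{chains}(i), $x_{-1}\in B_1$.

Calibrated steps have bounded length. Let $N\to\infty$ along a diagonal subsequence, and then extend the chain backwards. We get a bi-infinite chain that lies in $B_2$ for $k\ge0$. By Lemma \ref{chains}(i), it lies in $B_1$ for $k<0$. Now \eqref{mono} and Lemma \ref{chains}(ii) give, for every solution $u'$,
\[
 \int(u'-u)\,d\nu_2\le\int(u'-u)\,d\nu_1 .
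\]
That is, $\ell(u')\le\ell(u)$.

In the same way, a sequence along which system $2$ prevails gives a limit $\tilde u$ that minimizes $\ell$. The solution $u$ has a calibrated pair in $B_1\times B_2$, and $\tilde u$ has one in $B_2\times B_1$. So $u\ne\tilde u$. Since $\ep\mapsto\ell(u^\ep)$ is continuous, every number in $[\ell(\tilde u),\ell(u)]$ is the value of $\ell$ at some limit point. By Lemma \ref{chains}(iii), every normalized solution is a limit point.
\end{proof}

\subsection{Control of the Averages}

\begin{Lem}\label{control}
For rational $\rho$, the number $\chi_i(\rho)$ is a $C^1$ function of $V\in\cU_0$. For finitely many distinct pairs $(i,\rho)$ with $\rho$ rational, the differentials of these functions are linearly independent at every $V\in\cU_0$.
\end{Lem}

\begin{proof}
For periodic $w$, the periodic sequences $\xi_k(w)$ and $R_k(w)$ are fixed points of contractions that are $C^1$ jointly with $V$. This gives the first claim.

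Joining the minimizers along $\xi(w^{\rho,0})$ gives a periodic solution of $\ddot\gamma=DV(\gamma,t)$ on $\T^n$, with mean velocity $v_{i,0}+\rho e_i$. So distinct pairs give distinct orbits, and distinct solutions meet only at isolated times. Single out one of the given orbits. There is a small ball in $\T^n\times\T$ that meets a single strand $\gamma$ of it and none of the other orbits. Let $G=\zeta(x,t)|x-\gamma(t)|^2$, where $\zeta\ge0$ is a smooth cutoff supported in the ball and positive somewhere on $\gamma$.

Replace $V$ by $V+sG$ with $|s|$ small. All the orbits remain solutions. Their pieces remain the minimizers, by the convexity in Step 3 of the proof of Proposition \ref{model}. For the other orbits, $\chi$ does not change. For the chosen one,
\[
 \chi=\lim_{N\to\infty}\frac1N\Big(\frac12\log\det\HH_N-\sum_{k=0}^{N-1}\log\Theta_k\Big),
\]
where $\HH_N$ is the Hessian on $N$ sites and $\Theta_k$ is the value of $\Theta$ on the $k$-th edge. The quadratic form $D^2S$ is the minimum of the second variation over variations with prescribed ends. As $D^2G\ge0$ along the orbit, $\HH_N$ is nondecreasing in $s$. By the first formula in \eqref{amp}, the mean of $\log\Theta_k$ has a negative derivative in $s$. Thus $d\chi/ds>0$, which proves independence.
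\end{proof}

For $V=V_0$, Proposition \ref{model}(i) shows that $D^2S_{i,\sigma}$ is a constant matrix independent of $\sigma$. The two systems differ only by exchanging $e_1$ and $e_2$ in this matrix. So $\chi_1$ and $\chi_2$ are equal to the same constant. By Lemma \ref{control}, the open set
\[
 \cU=\big\{V\in\cU_0:\ \chi_1(\tfrac13)<\chi_2(\tfrac12)<\chi_1(\tfrac23)\big\}
\]
is nonempty. Let $\cZ$ be the union of the sets $\{V\in\cU:\chi_i(\rho)=\chi_{i'}(\rho')\}$ over all $(i,\rho)\ne(i',\rho')$ with $\rho,\rho'$ rational. By the same lemma, each of these sets is empty or a relatively closed $C^1$ hypersurface.

\subsection{Proofs of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $V\in\cU\setminus\cZ$. Then neither $\chi_i$ is constant on an interval. Call an open rectangle $I_1\times I_2\subset I_1^0\times I_2^0$ \emph{admissible} if
\[
 \chi_1(\rho_1(I_1))\cap\chi_2(\rho_2(I_2))\ \text{ contains a nonempty open interval }J.
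\]
The rectangle $I_1^0\times I_2^0$ is admissible, by the definition of $\cU$. Throughout, $P$ is given by \eqref{Pchoice}.

\smallskip
\noindent\textbf{Claim.} Given an admissible rectangle, $i\in\{1,2\}$ and $\delta>0$, there are two admissible rectangles of diameter less than $\delta$ whose closures are disjoint and contained in the given one. On each of them, system $i$ prevails at some fixed $\ep<\delta$.
\smallskip

By symmetry, assume $i=1$. Choose a rational $\rho$ interior to $\rho_1(I_1)$ such that $\kappa=\chi_1(\rho)$ lies in $J$. Let $p_1\in I_1$ be the largest number with $\rho_1(p_1)=\rho$.

In the interior of $\rho_2(I_2)$, the function $\chi_2-\kappa$ takes both signs and vanishes on no interval. The closures of $\{\chi_2>\kappa\}$ and $\{\chi_2<\kappa\}$ thus cover this interior, and by connectedness they meet at some point $\rho'$ of it. Then $\chi_2(\rho')=\chi_1(\rho)$, so $\rho'$ is irrational because $V\notin\cZ$. Let $p_2\in I_2$ be the unique number with $\rho_2(p_2)=\rho'$.

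At $(p_1,p_2)$, the first two terms of \eqref{expansion} agree for the two systems. Hence
\[
 \log\Lambda_1-\log\Lambda_2=\cE_1(\ep,p_1)-\cE_2(\ep,p_2)+O(\ep^{1/8}).
\]
By Lemmas \ref{lower} and \ref{upper}, this exceeds $1/|\log\ep|$ for arbitrarily small $\ep$. So system $1$ prevails at some $\ep<\delta$. By continuity, it prevails at the same $\ep$ on every small open rectangle $I_1'\times I_2'$ around $(p_1,p_2)$.

Such a rectangle is admissible. Indeed, $\rho_2(I_2')$ is a neighbourhood of $\rho'$, so its image under $\chi_2$ is a neighbourhood of $\kappa$. The set $\rho_1(I_1')$ contains a right neighbourhood of $\rho$, so its image under $\chi_1$ is a nondegenerate interval containing $\kappa$. Two different choices of $\rho$ prove the claim.

Apply the claim repeatedly, alternating $i$ and letting $\delta\to0$. The nested rectangles define a Cantor set of pairs $(p_1,p_2)$, and hence of vectors $P$. For each of them, both systems prevail at arbitrarily small $\ep$. Proposition \ref{criterion} concludes the proof.
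\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The set $\cU\cap X$ is open in $X$ and nonempty. Each hypersurface in $\cZ$ is the zero set of a $C^1$ function with nonzero differential. By density, this differential does not vanish identically on $X$. So the hypersurface meets $\cU\cap X$ in a relatively closed set with empty interior, and $\cZ\cap X$ is meagre.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}\label{Sstat}
It is enough to treat $n=3$, since variables on which nothing depends can be added. Write points as $(x,z)\in\T^2\times\T$, and let $N_1=\{z=0\}$ and $N_2=\{z=\frac12\}$.

\smallskip
\noindent\textbf{Step 1. The potentials.}
Let $\mathcal D_1$ and $\mathcal D_2$ be the sets of primitive $k\in\Z^2$ with $k_1+k_2$ odd and even, respectively. Each has a dense set of directions. Put
\[
 g_i(x)=2+\sum_{k\in\mathcal D_i}a_k\cos(2\pi k\cdot x),\qquad a_k=a\,e^{-|k|^2},
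\]
with $a>0$ so small that $1\le g_i\le3$ and $|Dg_i|\le\frac12$. Set
\[
 s(z)=\frac{\sin^22\pi z}{8\pi^2},\qquad\Phi=s(z)\big(g_1(x)\cos^2\pi z+g_2(x)\sin^2\pi z\big).
\]
Within distance $\frac14$ of $N_i$ we have $\Delta\Phi=g_i+O(s)$ and $\frac12\Phi_z^2=g_i^2s+O(s^2)$. For $\omega\in\R^2$ with $|\omega|<1$, take
\[
 P=(\omega,0),\qquad V=\omega\cdot D_x\Phi+\tfrac12|D\Phi|^2+M's^2 .
\]
The constant $M'$ is so large that $V\ge s/4$ for all such $\omega$. The potential $V$ is real analytic and vanishes exactly on $N_1\cup N_2$. The functions $g_i$ will act as the potentials of order $\ep$.

Constants are subsolutions at the level $|\omega|^2/2$, and $N_1$ carries straight orbits of velocity $\omega$. Hence $c_0=|\omega|^2/2$. The function $\psi=e^{-u^\ep/\ep}$ satisfies
\[
 \cL\psi:=-\tfrac\ep2\Delta\psi+\omega\cdot D_x\psi+\tfrac V\ep\psi=\lambda_\ep\psi,\qquad\lambda_\ep=(c_0-c_\ep)/\ep .
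\]
For smooth $\phi$ we have $e^{\phi/\ep}\cL e^{-\phi/\ep}=\frac12\Delta\phi+Q[\phi]/\ep$, where $Q[\phi]=V-\omega\cdot D_x\phi-\frac12|D\phi|^2$. The map $Q$ is concave, $Q[0]\ge s/4$, and $Q[\Phi]=M's^2$. Therefore
\begin{equation}\label{Qsign}
 Q[\kappa\Phi]\ge\tfrac{1-\kappa}4s\quad(0<\kappa<1),\qquad
 Q[\kappa\Phi]\le\tfrac{1-\kappa}4s+\kappa M's^2\quad(\kappa>1).
\end{equation}

In Steps 2 and 3, suppose that $\omega\ne0$ and $k\cdot\omega=0$ for some $k\in\mathcal D_1$. The nonzero numbers $k'\cdot\omega$, $k'\in\Z^2$, are then bounded away from zero. So $g_i=\bar g_i+\omega\cdot Dh_i$ with $h_i$ smooth, $\bar g_1=2+2a_k\cos(2\pi k\cdot x)$ and $\bar g_2=2$. Put $\phi_{i,\kappa}=\kappa(\Phi+\frac\ep2h_i)$ and $E_{i,\kappa}=e^{-\phi_{i,\kappa}/\ep}$. Within distance $\frac14$ of $N_i$,
\begin{equation}\label{WKB}
 \Big|\frac{\cL E_{i,\kappa}}{E_{i,\kappa}}-\frac\kappa2\bar g_i-\frac{Q[\kappa\Phi]}\ep\Big|\le C(s+\ep).
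\end{equation}

\smallskip
\noindent\textbf{Step 2. We have $\limsup\lambda_\ep<1$.}
Fix $\kappa>1$ and a small $\delta>0$. Let $\Gamma_1=-\frac12-\cos(2\pi k\cdot x)$ and $\Gamma_2=\delta^2-z^2$. On $\Omega=\{\Gamma_1>0,\ |z|<\delta\}$ consider $\underline\psi=\Gamma_1^2\Gamma_2^2E_{1,\kappa}$. Since $\omega\cdot D\Gamma_1=0$,
\[
 \frac{\cL\underline\psi}{\underline\psi}=\frac{\cL E_{1,\kappa}}{E_{1,\kappa}}
 +\sum_{l=1,2}\Big[-\ep\frac{|D\Gamma_l|^2}{\Gamma_l^2}-\ep\frac{\Delta\Gamma_l}{\Gamma_l}+2D\phi_{1,\kappa}\cdot\frac{D\Gamma_l}{\Gamma_l}\Big].
\]
We have $D\Gamma_l\ne0$ where $\Gamma_l=0$. So $-\frac12|D\Gamma_l|^2/\Gamma_l^2-\Delta\Gamma_l/\Gamma_l$ is bounded above on $\Omega$. The bracket for $l=2$ is thus at most $C\ep$, because $z\Phi_z\ge0$ for small $|z|$. By Young's inequality, the bracket for $l=1$ is at most $C\ep+2|D_x\phi_{1,\kappa}|^2/\ep\le C\ep+Cs^2/\ep$, where the coefficient of $s^2/\ep$ does not depend on $\delta$.

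Choose first $\delta$ and then $\ep$ small. Then \eqref{Qsign} and \eqref{WKB} give $\cL\underline\psi/\underline\psi\le\frac\kappa2(2-a_k)+C\ep$ in $\Omega$. The ratio $\underline\psi/\psi$ vanishes on $\partial\Omega$, and at its maximum $\lambda_\ep\le\cL\underline\psi/\underline\psi$. Letting $\kappa\downarrow1$ gives $\limsup\lambda_\ep\le1-a_k/2$.

\smallskip
\noindent\textbf{Step 3. The solution is large on $N_2$.}
Fix $\kappa\in(0,1)$ with $\kappa>\limsup\lambda_\ep$. On the slab $\{|z-\frac12|\le\frac14\}$ and for small $\ep$, \eqref{Qsign} and \eqref{WKB} give $(\cL-\lambda_\ep)E_{2,\kappa}\ge cE_{2,\kappa}$ with $c>0$. Since $(s')^2\le2s$ and $|s''|\le1$, we also have
\[
 (\cL-\lambda_\ep)\,e^{s/4\ep}\ge\Big(\frac s{8\ep}-2\Big)e^{s/4\ep}.
\]
The right side is negative only where $s\le16\ep$. There, both $E_{2,\kappa}$ and $e^{s/4\ep}$ are comparable to $1$. So $\overline\psi=C'E_{2,\kappa}+e^{s/4\ep}$ satisfies $\cL\overline\psi>\lambda_\ep\overline\psi$, for a constant $C'$ independent of $\ep$.

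It follows that $\psi/\overline\psi$ attains its maximum over the slab on the boundary, where $s=1/(8\pi^2)$. Thus $\psi\le Ce^{-1/(32\pi^2\ep)}\max\psi$ on $N_2$. For all small $\ep$ this gives
\begin{equation}\label{high}
 \min_{N_2}u^\ep>\min_{\T^3}u^\ep+\tfrac1{400}.
\end{equation}

\smallskip
\noindent\textbf{Step 4. Conclusion.}
For each $\delta>0$, the set of $\omega$ for which \eqref{high} holds at some $\ep<\delta$ is open. By Steps 2 and 3 it is dense in the unit disc. Using $\mathcal D_2$, the same is true with $N_1$ in place of $N_2$. By Baire's theorem, there is an $\omega$ for which each of the two inequalities holds at arbitrarily small $\ep$.

Suppose that $u^\ep\to u$ for this $\omega$. Then $u$ attains its minimum at a point outside $N_1\cup N_2$. At that point the supersolution inequality reads $\frac12|\omega|^2-V\ge c_0$, that is, $V\le0$. This contradicts $V\ge s/4>0$. \qed

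\end{document}
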